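# Favorite sites of Markov chains and of random walks on general graphs

Claude

*Autonomous unpublished manuscript*

**Summary.** Erdős and Révész asked where the most visited sites of the simple random walk on $\mathbb Z$ lie, and how many there can be. We study both questions for general Markov chains. On every infinite regular graph, the favorite sites of the simple random walk go to infinity, and three favorite sites occur infinitely often. Four favorite sites occur only finitely often on every infinite graph of at most quadratic growth. The same holds for every locally non-degenerate chain whose maximal local time exceeds the power $3+\varepsilon$ of the logarithm of its range, and this exponent is optimal. For an arbitrary recurrent chain, we give necessary and sufficient conditions for the favorite sites to be bounded, and to be tight. As an application, the randomly biased walk on a Galton–Watson tree eventually has at most three favorite sites for every $\kappa\in(1,\infty]$.

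## 1. Introduction

Two questions, raised by Erdős and Révész [9] for the simple random walk on $\mathbb Z$, have guided the work on most visited sites:

(a) Do the favorite sites stay near the starting point?

(b) How many sites can be favorite at the same time?

The expected answers were "yes" and "two", and both turned out to be wrong.

For (a), Bass and Griffin [3] proved that the favorite sites are transient; see Bass [1] for the rate. Transience also holds for classes of symmetric Lévy and Markov processes [2, 8, 15] and for Sinai's walk [12]. Hu and Shi [13] then found null-recurrent walks on trees with tight favorite sites. Chen, de Raphélis and Hu [5] showed that biased walks on Galton–Watson trees have bounded, tight or oscillating favorite sites, according to the value of a parameter $\kappa$.

For (b), Tóth [17] excluded four favorite sites on $\mathbb Z$, and Ding and Shen [7] proved that three occur infinitely often. Both proofs use the Ray–Knight description of the local times. Hao, Li, Okada and Zheng [11] obtained the same answer on $\mathbb Z^2$ from fine estimates on thick points. On $\mathbb Z^d$ with $d\ge3$ there is no finite bound [10, 11]. On Galton–Watson trees, [5] settles the case $\kappa>2$, where the favorite sites stay in a finite set.

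These results depend on the structure of the model at hand. Our aim is to obtain answers that do not.

Let $(X_n)_{n\ge0}$ be a Markov chain on a countable set $\mathbb S$, with transition probabilities $p(x,y)$ and $X_0=o$. Put
$$L_n(x):=\sum_{i=0}^n1_{\{X_i=x\}},\qquad L_n^*:=\max_xL_n(x),\qquad \mathbb F(n):=\{x:L_n(x)=L_n^*\},$$
and let $R_n:=\#\{X_0,\dots,X_n\}$. All graphs are connected, simple and locally finite, and $\mathbb B(x,r)$ denotes a ball for the graph distance.

For $q>0$, a pair $e=(x,y)$ of distinct sites is a *$q$-edge* if $q_e:=p(x,y)p(y,x)\ge q$. A finite set is *$q$-open* if each of its points is joined to its complement by a path of $q$-edges. Our non-degeneracy condition is:
$$\text{for some $q>0$, every set of four sites is $q$-open.}\tag{1.1}$$
It holds for every uniformly elliptic nearest-neighbor walk on an infinite graph. It does not require reversibility.

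The main result concerns question (b).

**Theorem 1.1.**

(i) *For the simple random walk on any infinite regular graph, almost surely $\#\mathbb F(n)=3$ for infinitely many $n$.*

(ii) *For the simple random walk on any infinite graph with $\sup_x\sup_{r\ge1}r^{-2}\#\mathbb B(x,r)<\infty$, almost surely $\#\mathbb F(n)\le3$ for all large $n$.*

(iii) *Let $X$ be any Markov chain satisfying (1.1), and let $\theta>3$. Almost surely on the event*
$$\{L_n^*\ge(\log R_n)^\theta\text{ for all large }n\},\tag{1.2}$$
*we have $\#\mathbb F(n)\le3$ for all large $n$.*

(iv) *There is an irreducible recurrent chain satisfying (1.1) for which, almost surely, (1.2) holds for every $\theta<3$ and $\#\mathbb F(n)\ge4$ infinitely often.*

Part (ii) applies to every infinite connected subgraph of $\mathbb Z^2$, for instance a supercritical percolation cluster or a spanning tree. Its proof also gives short proofs of the upper bounds for $\mathbb Z$ and $\mathbb Z^2$. We prove (i) for degrees $d\ge3$. The only remaining graph is $\mathbb Z$, which is covered by [7].

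We turn to question (a). When $X$ is irreducible and recurrent, let $\xi(x)$ be the number of visits to $x$ strictly before the first return to $o$. Put
$$\xi^*:=\max_x\xi(x),\qquad\pi(x):=\mathbb E\,\xi(x),\qquad\mathscr M:=\{x:\pi(x)=\sup\pi\}.$$
We call the favorite sites *tight* if for each $\varepsilon>0$ some finite set $K$ satisfies $\inf_n\mathbb P(\mathbb F(n)\subset K)\ge1-\varepsilon$.

**Theorem 1.2.** *In (i) and (ii), let $X$ be any irreducible recurrent Markov chain.*

(i) *If $\mathbb E\xi^*<\infty$, then $\mathscr M$ is finite and almost surely $\mathbb F(n)\subset\mathscr M$ for all large $n$. If $\mathbb E\xi^*=\infty$, then almost surely every finite set is disjoint from $\mathbb F(n)$ for infinitely many $n$.*

(ii) *The favorite sites are tight if and only if $r\,\mathbb P(\xi^*>r)\to0$ as $r\to\infty$. In that case $\mathscr M$ is finite and $\mathbb P(\mathbb F(n)\subset\mathscr M)\to1$.*

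(iii) *For the simple random walk on any infinite regular graph, almost surely $\operatorname{dist}(o,\mathbb F(n))\to\infty$. Moreover, for each $\varepsilon>0$ this distance eventually exceeds $L_n(o)^{1/2-\varepsilon}$.*

These criteria give a general form to the phase transition found in [5]. There the annealed tail of the maximal local time of an excursion has order $r^{-\kappa/2}$, $r^{-1}(\log r)^{-1/2}$ or $r^{-1}$, according as $2<\kappa<\infty$, $\kappa=2$ or $\kappa<2$; see also [6].

We record two consequences of Theorem 1.1.

**Corollary 1.3.** *The simple random walk satisfies $\limsup_n\#\mathbb F(n)=3$ almost surely on every infinite recurrent vertex-transitive graph. The same holds on every infinite regular graph on which $\liminf_n\log L_n(o)/\log n>0$ almost surely.*

The second consequence concerns the model of [5]. Each vertex of a supercritical Galton–Watson tree has finitely many children, which carry positive marks $A(y)$. The mark vectors of the different families are independent copies of $(A_1,\dots,A_\nu)$. Put $\Lambda_x:=1+\sum_{y\text{ child of }x}A(y)$. From $x$, the walk moves to a child $y$ with probability $A(y)/\Lambda_x$, and to the parent $\overleftarrow x$ with probability $1/\Lambda_x$. The root $\varnothing$ has an artificial reflecting parent.

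Let $\psi(t):=\mathbf E\sum_iA_i^t$. As in [5], assume that:

* $\psi(1)=1$, $\mathbf E\sum_iA_i|\log A_i|<\infty$ and $\mathbf E\sum_iA_i\log A_i<0$;
* either $\psi(\kappa)=1$ for some $\kappa\in(1,\infty)$, or $\psi<1$ on $(1,\infty)$ and $\kappa:=\infty$;
* $\mathbf E(\sum_iA_i)^\alpha<\infty$ for some $\alpha>\kappa$ (for some $\alpha>2$ if $\kappa=\infty$).

**Corollary 1.4.** *For every $\kappa\in(1,\infty]$, almost surely on the survival of the tree, $\#\mathbb F(n)\le3$ for all large $n$.*

The range $1<\kappa\le2$ was left open in [5]. No ellipticity is assumed.

All the upper bounds come from the following inequality, which is valid for every Markov chain and every starting point.

**Theorem 1.5.** *Let $k\ge1$ and $m\ge2$ be integers, and let $R,v\ge1$ and $q,\rho\in(0,1]$. Suppose that each site $x$ lies in a set $U(x)$ of at most $v$ sites such that*
$$\mathbb P_x\big(X\text{ returns to $x$ without leaving }U(x)\big)\ge1-\rho.$$
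*Then, with $c_k$ depending only on $k$,*
$$\mathbb P\big(\exists n:\ L_n^*=m,\ R_n\le R,\ \#\mathbb F(n)=k+1,\ \mathbb F(n)\text{ is $q$-open}\big)\le c_k\Big(\frac{\log(mv)+\rho\log R}{q^2m}\Big)^{k/2}.$$

The choice $v=\rho=1$ is always allowed.

Here is the idea of the proof. Given a path that ends in a tie, we insert two-step loops at the tied sites, which lifts them above all their competitors. The tied sites and the numbers of inserted loops can then be read off from the new path, up to boundedly many choices. The new paths have small total weight, because a trajectory has only one time at which a $j$-th site reaches a given level. Thus we never have to count the nearly favorite sites. For Theorem 1.1(i) we run this operation backwards, and then use a weighted second moment.

Summing over the value $m$ of the maximum goes back to Tóth [17], and the second moment method was applied to ties by Ding and Shen [7]. Treating two-step loops as a separate source of randomness is an idea used in [11].

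The paper is organized as follows.

* Section 2 introduces the operations on paths and recalls two inequalities.
* Section 3 proves Theorem 1.5.
* Sections 4 and 5 prove Theorem 1.1.
* Section 6 proves Theorem 1.2.
* Section 7 proves the corollaries.

The letters $c,c'$ denote positive constants that may change from line to line. We write $f\asymp g$ when $f/g$ lies between two such constants.

## 2. Preliminaries

### 2.1. Levels and ranks

A *path* is a finite sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ with $\gamma_0=o$ and
$$\mu(\gamma):=\prod_{i<n}p(\gamma_i,\gamma_{i+1})>0.$$
We regard $\mu$ as an infinite measure on the paths of all lengths. Let $\ell(x)$ be the number of visits of $\gamma$ to $x$.

To allow conditioning on the past, we fix a finitely supported function $b:\mathbb S\to\{0,1,\dots\}$ and put $L:=b+\ell$. We take $b=0$ everywhere except in Section 5.

The *level* of $\gamma$ is $L(\gamma_n)$. Its *leaders* are the sites $x$ with $L(x)\ge L(\gamma_n)$, and its *rank* is the number of leaders. Let $\Omega(m,j)$ be the set of paths of level $m$ and rank $j$. Let $T(m,j)$ be the first time at which $j$ sites satisfy $L\ge m$.

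**Lemma 2.1.** *We have $\mu(\Omega(m,j))\le1$. If $m>\max b$, then $\mu(\Omega(m,j))=\mathbb P(T(m,j)<\infty)$.*

*Proof.* If $(X_0,\dots,X_n)\in\Omega(m,j)$, then at time $n$ the site $X_n$ becomes the $j$-th site with $L\ge m$. Hence $n=T(m,j)$. The converse holds when $m>\max b$. Now sum over $n$. $\square$

### 2.2. Inserting and deleting loops

Let $e=(x,y)$ with $x\neq y$ and $q_e>0$. An *$e$-loop* of $\gamma$ is an occurrence of the block $x,y,x$. Let $B_e$ be the number of $e$-loops. To *insert* an $e$-loop is to replace one occurrence of $x$ by $x,y,x$, and to *delete* one is the inverse operation. Insertion preserves both endpoints and adds one to each of $\ell(x)$, $\ell(y)$ and $B_e$.

For a set $\mathcal A$ of paths visiting $x$, let $\mathcal A^{+a}$ and $\mathcal A^{-a}$ be the sets of paths obtained from its elements by inserting, respectively deleting, $a$ such loops. Put
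$$\lambda_e^a(\gamma):=\prod_{i=0}^{a-1}\frac{q_e\,(\ell(x)+i)}{B_e+1+i}.\tag{2.1}$$

**Lemma 2.2.** *For $a\ge0$,*
$$\sum_{\gamma\in\mathcal A}\lambda_e^a(\gamma)\mu(\gamma)\le\mu(\mathcal A^{+a}).\tag{2.2}$$
*If $B_e\ge a$ on $\mathcal A$, then also*
$$\mu(\mathcal A)\le\sum_{\gamma\in\mathcal A^{-a}}\lambda_e^a(\gamma)\mu(\gamma).\tag{2.3}$$

*Proof.* Let $I$ be the Markov kernel that inserts a loop at a uniformly chosen visit to $x$. Let $D$ be the kernel that deletes a uniformly chosen $e$-loop.

Suppose that $\gamma'$ is obtained from $\gamma$ by lengthening a maximal run of $g\ge0$ consecutive loops. Then
$$I(\gamma,\gamma')=\frac{g+1}{\ell(x)},\qquad D(\gamma',\gamma)=\frac{g+1}{B_e+1},\qquad\mu(\gamma')=q_e\,\mu(\gamma),$$
where $\ell$ and $B_e$ refer to $\gamma$. By iteration,
$$\mu(\gamma')D^a(\gamma',\gamma)=\lambda_e^a(\gamma)\,\mu(\gamma)I^a(\gamma,\gamma').$$
Summing over $\gamma\in\mathcal A$ and all $\gamma'$ gives (2.2). Summing over $\gamma'\in\mathcal A$ and all $\gamma$ gives (2.3). $\square$

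When an $(x',y')$-loop is inserted or deleted, every block of three consecutive sites that is created or destroyed contains $x'$. Therefore
$$\text{operations on $(x',y')$-loops do not change $B_{(x,y)}$ if $x'\notin\{x,y\}$.}\tag{2.4}$$

### 2.3. Two known inequalities

**Fact 2.3** (cf. Serfling [16]). *Arrange $B$ ones and $n-B$ zeros in uniformly random order. Let $D_t$ be the sum of the first $t$ terms minus $tB/n$. For $u\ge1$ and $y>0$,*
$$\mathbb P\Big(\max_{t\le u\wedge n}|D_t|\ge y\Big)\le4e^{-y^2/(8u)}.$$

Indeed, $D_t/(n-t)$ is a martingale whose increments are bounded by $2/n$ for $t\le n/2$, so Azuma's inequality applies. For $t>n/2$, read the sequence backwards.

**Fact 2.4** (Bentkus [4]). *Let $W_u$ be a sum of $u$ independent copies of a centered vector $Y\in\mathbb R^N$ with invertible covariance $\Sigma$. Let $Z$ be centered Gaussian with covariance $\Sigma$. For every convex Borel set $C$,*
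$$|\mathbb P(W_u/\sqrt u\in C)-\mathbb P(Z\in C)|\le cN^{1/4}u^{-1/2}\,\mathbb E|\Sigma^{-1/2}Y|^3,$$
*where $c$ is universal.*

## 3. Proof of Theorem 1.5

We first bound the weight of the ties in which no favorite site has too many loops.

**Lemma 3.1.** *Let $\Delta\ge\sqrt m$. Let $\mathcal A$ consist of the paths in $\Omega(m,k+1)$ such that $\max L=m$, the set $S$ of leaders is $q$-open, and $B_e\le q_em+\Delta$ for every $q$-edge $e$ starting in $S$. Then*
$$\mu(\mathcal A)\le c_k\Big(\frac{\Delta}{qm}\Big)^k.$$

*Proof.* Put $w:=\lfloor qm/\Delta\rfloor$, so that $w\le\Delta$. By Lemma 2.1 we may assume $w\ge1$.

For each $q$-open set $S$ of $k+1$ sites, make the following choices once and for all. List $S$ as $x_0,\dots,x_k$ in non-increasing order of distance to $S^c$ in the graph of $q$-edges. Choose a $q$-edge $e_i=(x_i,y_i)$ with $y_i$ closer to $S^c$ than $x_i$ is. Then $y_i\notin\{x_0,\dots,x_i\}$.

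Let $\mathcal A_S$ be the set of paths in $\mathcal A$ with leaders $S$, and let $\mathbf a\in\{1,\dots,w\}^{k+1}$. Insert $a_i$ loops on $e_i$, successively for $i=0,\dots,k$. Call the resulting set of paths $\mathcal A_{S,\mathbf a}$.

At the start of step $i$ we have $\ell(x_i)\ge m$, and $B_{e_i}$ still has its original value by (2.4). Each factor in (2.1) is thus at least
$$\frac{q_{e_i}m}{q_{e_i}m+2\Delta}\ge\Big(1+\frac2w\Big)^{-1}.$$
So (2.2) gives $\mu(\mathcal A_S)\le e^{2(k+1)}\mu(\mathcal A_{S,\mathbf a})$.

In a path of $\mathcal A_{S,\mathbf a}$, the set $\{L>m\}$ contains $S$ and is contained in $S\cup\{y_0,\dots,y_k\}$. Such a path ends in $S$. Its level therefore lies in $\{m+1,\dots,m+(k+1)w\}$, and its rank is at most $2k+2$. By Lemma 2.1, all these paths together have weight at most $2(k+1)^2w$.

A given path belongs to $\mathcal A_{S,\mathbf a}$ for at most $2^{2k+2}$ pairs $(S,\mathbf a)$. Indeed $S\subset\{L>m\}$, and $\mathbf a$ is then determined by the triangular system
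$$L(x_i)=m+a_i+\sum_{h<i:\ y_h=x_i}a_h.$$
Summing over $S$ and $\mathbf a$ yields $w^{k+1}\mu(\mathcal A)\le c_kw$, which proves the lemma. $\square$

A favorite site is selected among many candidates, so its loop counts could be atypical. The next lemma limits this effect.

**Lemma 3.2.** *In the setting of Theorem 1.5, assume $q\ge m^{-1/2}$. There is a number $\Delta$ with*
$$\sqrt m\le\Delta\le c_k\sqrt{m(\log(mv)+\rho\log R)}$$
*such that the following holds with probability at least $1-2m^{-k}$. If $x$ is among the first $R$ sites to be visited and among the first $k+1$ sites to be visited $m$ times, then at the $m$-th visit to $x$ we have $B_e\le q_em+\Delta$ for all $q$-edges $e=(x,y)$.*

*Proof.* At most $1/q\le m$ of the $q$-edges start at any given site $x$. Add their endpoints to $U(x)$, so that now $\#U(x)\le v+m$.

Call an excursion from $x$ *short* if it returns to $x$ without leaving $U(x)$, and *long* otherwise. Let $\rho_x\le\rho$ be the probability that an excursion is long. Put
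$$t:=\sqrt{2m\rho\log(Rm^k)},\qquad u:=\log\big(m^{k+1}(k+v+m)\big),\qquad\Delta:=t+\sqrt{mu}.$$

On the event that $x$ is visited $m$ times, let $J_x$ be the number of long excursions among its first $m-1$. Apply the strong Markov property when the $i$-th new site is reached, for each $i\le R$. The binomial lower tail bound shows that, outside an event of probability $Re^{-t^2/(2m\rho)}=m^{-k}$, each of the first $R$ sites that is visited $m$ times satisfies
$$J_x\ge(m-1)\rho_x-t.\tag{3.1}$$

Let $H_x$ be the event that $x$ is visited $m$ times and that, at its $m$-th visit, at most $k$ sites *outside* $U(x)$ have local time at least $m$. On $H_x$, the path stopped at this visit has level $m$ and rank at most $k+v+m$. By Lemma 2.1,
$$\sum_x\mathbb P(H_x)\le k+v+m.\tag{3.2}$$

Fix $x$, and consider the path up to the $m$-th visit to $x$. Condition on its initial piece up to the first visit, on which of its $m-1$ excursions are long, and on the long excursions themselves. This determines $J_x$ and whether $H_x$ occurs.

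The short excursions remain independent. Each is an $e$-loop with probability $q_e/(1-\rho_x)\le1$. When (3.1) holds, the conditional mean of $B_e$ is therefore at most $q_em+t$. By Hoeffding's inequality, $B_e>q_em+\Delta$ then has conditional probability at most $e^{-2u}$.

Each of the first $k+1$ sites to be visited $m$ times satisfies $H_x$. Summing over $e$ and $x$ and using (3.2), the remaining failure probability is at most $m(k+v+m)e^{-2u}\le m^{-k}$. $\square$

*Proof of Theorem 1.5.* The bound is trivial if $q<m^{-1/2}$. Otherwise take $\Delta$ from Lemma 3.2. If the event in the theorem occurs at some time, it also occurs at time $T(m,k+1)$, with the same favorite sites. Outside an event of probability $2m^{-k}$, the path stopped at that time belongs to the set $\mathcal A$ of Lemma 3.1. The theorem follows. $\square$

## 4. Proof of Theorem 1.1: Parts (ii), (iii) and (iv)

At a fixed value of $L^*_n$, the set $\mathbb F(n)$ grows one site at a time. For the upper bounds it is thus enough to exclude exactly four favorite sites.

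### 4.1. Proof of (iii)

On the event (1.2) we have $L_n^*\to\infty$, because $L_n^*R_n>n$. Apply Theorem 1.5 with $k=3$, $v=\rho=1$ and $R=\exp(m^{1/\theta})$. The bound is $c\,m^{-\frac32(1-1/\theta)}$, which is summable in $m$ for $\theta>3$. The Borel–Cantelli lemma concludes the proof. $\square$

### 4.2. Proof of (ii)

The degrees are bounded, so (1.1) holds.

Let $\Pi_i$ be the set of edges between the spheres of radii $i-1$ and $i$ around $x$. The growth assumption and the Cauchy–Schwarz inequality give $\sum_{2^j<i\le2^{j+1}}1/\#\Pi_i\ge c$. By the Nash-Williams inequality [14, Chapter 2], uniformly in $x$,
$$\mathbb P_x\big(X\text{ leaves $\mathbb B(x,r)$ before returning to }x\big)\le\frac c{\log r},\qquad r\ge2.\tag{4.1}$$

We first bound the range. Let $m$ be large, put $r:=e^{\sqrt m}$, and cut the walk into successive trials. A trial starting at $x$ succeeds when it completes $m$ returns to $x$, and fails if it leaves $\mathbb B(x,r)$ before that.

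By (4.1), each trial has conditional probability at least $e^{-c\sqrt m}$ of success. Hence, with probability at least $1-e^{-m}$, one of the first $\lceil me^{c\sqrt m}\rceil$ trials succeeds. A trial visits at most $cr^2$ sites. So on this event $R_n\le e^{c'\sqrt m}$ as long as $L_n^*\le m$.

Now apply Theorem 1.5 with $k=3$, $R=e^{c'\sqrt m}$ and $U(x)=\mathbb B(x,\exp(m^{1/4}))$. Here $\log v\le cm^{1/4}$, and $\rho\le cm^{-1/4}$ by (4.1). We obtain
$$\mathbb P\big(\exists n:\ L_n^*=m,\ \#\mathbb F(n)\ge4\big)\le e^{-m}+c\,m^{-9/8},$$
which is summable. Since $L_n^*\to\infty$, this proves (ii). $\square$

### 4.3. Proof of (iv)

For $i\ge1$ let $M_i:=\lceil e^{2i^2}\rceil$ and $n_i:=\lceil\exp(M_i^{1/3})\rceil$. Let $(\varepsilon_i)$ be the probability vector proportional to $(e^{-i^2})$. Take a site $o$ and disjoint oriented cycles of lengths $n_i$, and attach four leaves to each of these sites.

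From a site that is not a leaf, the chain moves to each of its leaves with probability $1/8$, and returns at the next step. With probability $1/2$ it *advances*, as follows:

* from $o$, to the first site of cycle $i$ with probability $\varepsilon_i$;
* from the last site of cycle $i$, to $o$ with probability $1/M_i$, and to the first site of that cycle otherwise;
* from any other site, to the next site of its cycle.

This chain is irreducible and recurrent, and (1.1) holds with $q=1/8$. A leaf is never visited more often than its neighbor.

*Ties within a cycle.* Consider the first sojourn in cycle $i$. Write $M=M_i$, $n=n_i$ and $\delta=M^{-1/3}$. After $t$ rounds, the local times on the cycle are $n$ independent copies of $S_t$, a sum of $t$ independent geometric variables of mean $2$. These processes are independent of the number of rounds, which is at least $2M$ with probability at least $c$.

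For $M\le t\le2M$, let $h_t$ be the least integer with $\mathbb P(S_t>h_t)\le1/n$. Moderate deviations give $h_t-2t\asymp M^{2/3}$. The ratio
$$\frac{\mathbb P(S_t=h+1)}{\mathbb P(S_t=h)}=1-\frac{h-2t+2}{2(h-t+1)}$$
decreases in $h$, and its distance to $1$ is of order $\delta$ on $I_t:=[h_t,h_t+1/\delta]$. It follows that $\mathbb P(S_t=h)\asymp\delta/n$ for $h\in I_t$.

Let $Z$ count the triples $(t,h,Q)$ with $M\le t\le2M$, $h\in I_t$ and $\#Q=4$ such that, after $t$ rounds, the copies indexed by $Q$ equal $h$ and all others are at most $h$. Then $\mathbb EZ\asymp M\delta^{-1}\delta^4=1$.

For the second moment, drop the condition on the other copies. This does not change the order of the mean. Given one triple, consider the triples $(t+s,h',Q')$ with $s\ge0$ fixed and $\#(Q\cap Q')=j$. Their expected number is at most $c\delta^3$ if $j=0$. For $j\ge1$ it is at most
$$c\,\delta^{4-j}\sum_{h'}\mathbb P(S_s=h'-h)^j\le c\,\delta^{4-j}(1+s)^{-(j-1)/2}\le c\big(\delta^3+(1+s)^{-3/2}\big).$$
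The sum over $s\le M$ is bounded, so $\mathbb EZ^2\le c$ and $\mathbb P(Z>0)\ge c'$.

First sojourns in different cycles are independent. Hence, for infinitely many $i$, four sites share the maximum on cycle $i$ during the first sojourn there, at a value at least $2M_i$.

*Comparison with the other sites.* The expected number of rounds made before entering a cycle of index at least $i$ is at most
$$\sum_{j<i}\varepsilon_jM_j/\varepsilon_i\le cM_ie^{-2i}.$$
By the Borel–Cantelli lemma, almost surely for all large $i$:

* cycle $i$ is entered before any cycle of higher index;
* fewer than $M_i/10$ rounds precede this entry;
* the first sojourn in cycle $i$ lasts at least $M_i/i^2$ rounds.

A sum of $\lceil M_i/10\rceil+1$ of the geometric variables exceeds $M_i$ with probability at most $e^{-cM_i}$. A union bound over the earlier sites shows that, for large $i$, all local times are at most $M_i$ when cycle $i$ is first entered. The ties found above are therefore ties among favorite sites.

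Finally, between the first entries into cycles $i$ and $i+1$, we have $\log R_n\le cM_i^{1/3}$ and $L_n^*\ge M_{i-1}/i^2=M_i^{1-o(1)}$. This gives (1.2) for every $\theta<3$. $\square$

## 5. Proof of Theorem 1.1: Part (i)

Let the graph be $d$-regular with $d\ge3$, and put $q:=d^{-2}$. The starting point and the function $b$ of Section 2.1 are arbitrary. **Constants do not depend on them**, although the meaning of "$m$ large" may depend on $b$. We always assume $\max b\le\sqrt m$.

The walk reaches infinitely many new sites. At each of them it has probability at least $q^m$ of making $m$ immediate loops. Hence every $T(m,j)$ is almost surely finite, and $\mu$ restricted to $\Omega(m,j)$ is the law of the path stopped at $T(m,j)$.

### 5.1. The three largest local times are close

Let $N_{xy}$ be the number of steps of a path from $x$ to $y$. A *class* is a set of all paths with a given vector $\ell$ and a given endpoint. The measure $\mu$ is uniform on each class.

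**Lemma 5.1.** *Fix a class with $\max\ell\le2m$, an edge $e=(x,y)$ and $K\ge2$. Except for a proportion $c/K^2$, the paths in the class satisfy*
$$N_{xy}\le\sqrt{\ell(y)\,(B_e+K\sqrt m)}+K\sqrt m.\tag{5.1}$$

*Proof.* Reversing each complete excursion from $x$ independently with probability $1/2$ preserves the uniform law on the class. Under this randomization, $N_{xy}-N_{yx}$ is a sum of at most $2m$ independent symmetric variables bounded by $1$, plus a term bounded by $1$. Thus $N_{yx}\ge N_{xy}-K\sqrt m+1$ except with probability $c/K^2$.

A uniform permutation of the $n=\ell(y)-1$ complete excursions from $y$ also preserves the law. We may assume $n\ge1$. Let $\alpha$ of these excursions end with a step from $x$, and let $\beta$ of them begin with a step to $x$. Then $\alpha\ge N_{xy}-1$ and $\beta\ge N_{yx}-1$.

Let $Y$ count the places where an excursion of the first kind is followed by one of the second kind. We have $Y\le B_e$, and the mean of $Y$ over permutations is at least $\alpha\beta/n-1$. A transposition changes $Y$ by at most $4$. Revealing the permutation one term at a time therefore gives $\operatorname{Var}Y\le16n$.

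Hence $\alpha\beta\le\ell(y)(B_e+K\sqrt m)$ except with probability $c/K^2$. The two estimates imply (5.1). $\square$

**Lemma 5.2.** *For each $\varepsilon>0$ there is $A$ such that, for large $m$,*
$$\mu\{\gamma\in\Omega(m,3):\max L>m+A\sqrt m\}\le\varepsilon.$$

*Proof.* For $j\in\{1,2\}$, let $\mathcal G_j$ be the set of paths in $\Omega(m,j)$ such that $\max L\le2m$ and every site other than the leaders has $L\le m-A\sqrt m$. We first show that
$$\lim_{A\to\infty}\limsup_{m\to\infty}\mu(\mathcal G_j)=0,\tag{5.2}$$
uniformly in $b$ and in the starting point.

The set $\mathcal G_j$ is a union of classes. In each class choose a site $x$ maximizing $L$. Fix $K\ge4$, and discard a weight $c/K^2$ so that (5.1) holds for all neighbors $y$ of $x$.

Suppose that $B_{(x,y)}\le q\ell(x)+K\sqrt m$ for every neighbor $y$. By (5.1) and the inequality of arithmetic and geometric means,
$$N_{xy}\le\frac{\ell(x)+\ell(y)}{2d}+cK\sqrt m.$$
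Every neighbor has $\ell(y)\le\ell(x)+\sqrt m$. At least one neighbor is not a leader, and so has $\ell(y)\le\ell(x)-(A-1)\sqrt m$. Summing over $y$ gives
$$\ell(x)-1\le\sum_yN_{xy}\le\ell(x)-\frac{A\sqrt m}{2d}+cK\sqrt m.$$
This is impossible if $A\ge c'K$. For such $A$, some edge $e=(x,y)$ therefore has $B_e>q\ell(x)+K\sqrt m$.

Delete $a:=\lfloor\sqrt m\rfloor$ loops on this edge. Since $q\ell(x)\le m$, the resulting path satisfies, for large $m$,
$$\lambda_e^a\le\Big(1+\frac{K-1}{\sqrt m}\Big)^{-a}\le e^{-K/2}.$$
It has level $m$ or $m-a$, and rank at most $2$. Moreover $x$ is one of its at most two sites with $L>m-A\sqrt m$, so it arises from at most $2d$ edges $e$. By (2.3) and Lemma 2.1,
$$\mu(\mathcal G_j)\le c/K^2+8de^{-K/2}.$$
This proves (5.2).

Now put $h:=\lceil2A\sqrt m\rceil$. Apply (5.2) with $j=1$ at level $m+2h$, and then with $j=2$ at level $m+h$. For $A$ large, with probability at least $1-\varepsilon$,
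$$T(m,3)\le T(m+h,2)\le T(m+2h,1).$$
On this event $\max L\le m+2h$ at time $T(m,3)$. $\square$

### 5.2. A weighted count of ties

For $\gamma\in\Omega(m,3)$, let $z$ be its endpoint and let $x_1,x_2$ be the other two leaders, in a fixed order. Since $d\ge3$, each $x_i$ has a neighbor $y_i\notin\{z,x_1,x_2\}$. Choose it by a rule depending only on $(z,x_1,x_2)$, and put $e_i:=(x_i,y_i)$.

Operations on one of these two edges do not change the level. By (2.4), they also do not change the factors (2.1) of the other edge. So Lemma 2.2 applies to both edges together, with factor $\lambda_{e_1}^{a_1}\lambda_{e_2}^{a_2}$.

Call $\gamma\in\Omega(m,3)$ a *tie* if $\max L=m$. For a tie, define
$$w_i:=\frac m{\max(\sqrt m,\ B_{e_i}-qm)}\in[1,\sqrt m\,].$$

**Lemma 5.3.** *For large $m$, the sum of $w_1w_2\,\mu(\gamma)$ over the ties of level $m$ is at least $c$.*

*Proof.* Consider the paths of $\Omega(m,3)$ with $\max L\le2m$ and $B_{e_i}<q\ell(x_i)-A\sqrt m$, where $A\ge4$. With $a:=\lfloor\sqrt m\rfloor$, they satisfy $\lambda_{e_i}^a\ge e^{A/2}$ for large $m$. Inserting $a$ loops on $e_i$ gives a path in $\Omega(m,3)\cup\Omega(m,4)$ of which $x_i$ is a leader. By (2.2), the original paths have weight at most $8de^{-A/2}$.

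By this and Lemma 5.2, we can fix $A$ so that a subset of $\Omega(m,3)$ of weight at least $1/2$ satisfies
$$a_i:=L(x_i)-m\le A\sqrt m,\qquad B_{e_i}\ge q\ell(x_i)-A\sqrt m\qquad(i=1,2).$$
Deleting $a_i$ loops on each $e_i$ produces a tie with the same $(z,x_1,x_2)$ and with $B_{e_i}\ge qm-3A\sqrt m$. By (2.3),
$$\frac12\le\sum_\gamma\mu(\gamma)\prod_{i=1}^2\ \sum_{0\le a\le A\sqrt m}\lambda_{e_i}^a(\gamma),\tag{5.3}$$
where $\gamma$ runs over such ties.

Each factor of $\lambda_{e_i}^a$ in (5.3) is at most $(qm+A\sqrt m)/B_{e_i}$. There are two cases.

* If $B_{e_i}\le qm+2A\sqrt m$, the factors are at most $1+c/\sqrt m$. The inner sum is then at most $c\sqrt m\le c'w_i$.
* Otherwise the factors are at most $1-1/(2w_i)$, because $B_{e_i}\le m$. The inner sum is then at most $2w_i$.

The lemma follows from (5.3). $\square$

For a tie, let $B_i(t)$ be the number of $e_i$-loops among the last $t$ complete excursions from $x_i$, or among all of them if there are fewer than $t$. Put $\varphi_m(t):=\log\log(16m/t)$, which exceeds $1$ for $t\le m$. Call the tie *good* if
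$$B_i(t)\le qt+c_0\Big(\frac t{w_i}+\sqrt{t\,\varphi_m(t)}\Big),\qquad1\le t\le m,\quad i=1,2.\tag{5.4}$$

We check that most ties are good when the constant $c_0$ is large. Permuting the excursions from $x_i$ preserves $\mu$, the set of ties, and $w_1,w_2$. There are at least $m-2\sqrt m$ such excursions, so the proportion of $e_i$-loops among them is at most $q+c/w_i$. Apply Fact 2.3 on each range $2^{-j-1}m<t\le2^{-j}m$. For each $i$, the proportion of permutations violating (5.4) is at most
$$4\sum_{j\ge0}\big((j+4)\log2\big)^{-c_0^2/16}\le\frac14.$$

Let $\zeta_m:=w_1w_2/m$ if the path stopped at $T(m,3)$ is a good tie, and $\zeta_m:=0$ otherwise. Lemma 5.3 now gives, for large $m$,
$$0\le\zeta_m\le1,\qquad\mathbb E\zeta_m\ge c/m.\tag{5.5}$$

**Lemma 5.4.** *Let $m'=m+s$ with $s\ge1$. On $\{\zeta_m>0\}$,*
$$\mathbb E\big(\zeta_{m'}\mid X_0,\dots,X_{T(m,3)}\big)\le c\,\frac{\varphi_{m'}(s)}s.$$

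*Proof.* Fix the past, and apply Section 2 to the continuation of the walk, adding the earlier visits to $b$. Write $\varphi=\varphi_{m'}(s)$.

Consider a continuation $\gamma$ that completes a good tie at level $m'$. Let $x_i,e_i,w_i$ refer to this tie, and let $\ell$ and $B_{e_i}$ refer to $\gamma$ alone. No local time exceeded $m$ in the past, so $s\le\ell(x_i)\le m'$. Also $B_{e_i}\le B_i(\ell(x_i))$.

Put $v_i:=\min(w_i,\sqrt{s/\varphi})$. By (5.4), for $0\le a\le v_i$,
$$\frac{B_{e_i}+a}{q\,\ell(x_i)}\le1+c\Big(\frac1{w_i}+\sqrt{\frac\varphi s}\Big)\le1+\frac{c'}{v_i}.$$
Hence $\lambda_{e_i}^a(\gamma)\ge c$ for these $a$.

Insert $a_i\in[0,v_i]$ loops on each $e_i$. The resulting path has level $m'$ and rank at most $5$. It determines $(x_1,x_2)$ up to six choices, and then $a_i=L(x_i)-m'$. Summing (2.2) over $z,x_1,x_2,a_1,a_2$ and using Lemma 2.1, we get
$$\sum_\gamma v_1v_2\,\mu(\gamma)\le c.$$
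Since $w_i\le\sqrt{m'}$, we have $v_i\ge w_i\sqrt{s/(\varphi m')}$. This proves the lemma. $\square$

### 5.3. End of the proof

Let $\alpha_m:=1/(\log m\,\log\log m)$. For large $M$ and $N>M$, put
$$Z:=\sum_{m=M}^N\alpha_m\zeta_m,\qquad\sigma:=\sum_{m=M}^N\frac{\alpha_m}m.$$
Then $\mathbb EZ\ge c\sigma$ by (5.5), and $\sigma\to\infty$ as $N\to\infty$.

For $m\ge M$, separating $m'\le2m$ from $m'>2m$ gives
$$\sum_{m<m'\le N}\alpha_{m'}\frac{\varphi_{m'}(m'-m)}{m'-m}\le c\,\alpha_m\log m\,\log\log m+c\sigma\le c(1+\sigma).$$
By Lemma 5.4, $\mathbb EZ^2\le c(1+\sigma)\,\mathbb EZ$. So $\mathbb P(Z>0)\ge c$ for large $N$, with $c$ depending only on $d$.

Apply this to the walk after time $n$, with $b=L_{n-1}$. We obtain
$$\mathbb P\big(\exists n'>n:\#\mathbb F(n')=3\mid X_0,\dots,X_n\big)\ge c\qquad\text{for all }n\ge1.$$
By Lévy's zero–one law, three favorite sites almost surely occur after any given time. $\square$

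## 6. Proof of Theorem 1.2

For a recurrent chain, let $\tau_k$ be the $k$-th return time to $o$. Let $\xi_1,\xi_2,\dots$ be the local time vectors of the successive excursions, and put $S_k:=\xi_1+\dots+\xi_k$. For $\tau_k\le n<\tau_{k+1}$ we have $S_k\le L_n\le S_{k+1}$ and $L_n(o)=k+1$. By the law of large numbers,
$$\text{almost surely, each $x\notin\mathscr M$ is a favorite site only finitely often.}\tag{6.1}$$

### 6.1. Proof of (i)

This part is a direct use of the strong law and its converse.

Suppose $\mathbb E\xi^*<\infty$. An excursion visits finitely many sites, so dominated convergence gives a finite set $K$ with $\mathbb E\max_{x\notin K}\xi(x)<1/2$. Then $\mathscr M\subset K$, and eventually $\max_{x\notin K}S_{k+1}(x)<k$. The claim follows from (6.1).

Suppose $\mathbb E\xi^*=\infty$. Then $\limsup_k\max_x\xi_k(x)/k=\infty$ by the Borel–Cantelli lemma, whereas $S_k=O(k)$ on each finite set. $\square$

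### 6.2. Proof of (ii)

The main step is a maximal inequality whose constant does not depend on the chain.

**Lemma 6.1.** *Let $o\in K\subset\mathbb S$ and $\eta:=\max_{x\notin K}\xi(x)$. Suppose that $\mathbb P(\eta>r)\le\varepsilon/r$ for all $r>0$. Then for $k\ge1$ and $0<t\le1$,*
$$\mathbb P\Big(\max_{x\notin K}S_k(x)>tk\Big)\le\frac{200\,\varepsilon}{t^2}.$$
*Moreover $\pi\le8\varepsilon$ outside $K$.*

*Proof.* Let $\eta'$ be the largest local time outside $K$ before the chain hits $o$. For $x\notin K$, let $r(x)$ be the least $r\in\{1,2,4,\dots\}$ with $\mathbb P_x(\eta'>r)\le1/2$. Put
$$G_r:=\{x\notin K:r(x)=r\},\qquad\eta_r:=\max_{x\in G_r}\xi(x).$$

For $x\in G_r$ we have $\mathbb P_x(\eta'>r/2)>1/2$; this also holds for $r=1$. By the strong Markov property,
$$\mathbb P(\eta_r>0)\le2\,\mathbb P(\eta>r/2)\le4\varepsilon/r.$$

From its first visit to $G_r$, cut the excursion into stages. A new stage begins at the moment some site of $G_r$ would receive its $(r+1)$-th visit of the current stage. Every stage starts in $G_r$, so it is followed by another one with conditional probability at most $1/2$. Hence
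$$\mathbb P(\eta_r>jr)\le2^{-j}\,4\varepsilon/r\quad(j\ge0),\qquad\mathbb E\eta_r\le8\varepsilon,\qquad\mathbb E\eta_r^2\le24\varepsilon r.$$
In particular $\pi\le8\varepsilon$ outside $K$.

We may assume $8\varepsilon\le t/2$, since otherwise the claimed bound is trivial. The maximum of $S_k$ over $G_r$ is at most a sum of $k$ independent copies of $\eta_r$. Use Chebyshev's inequality for $r\le k$, and the bound on $\mathbb P(\eta_r>0)$ for $r>k$. Summing over dyadic $r$, the probability in the lemma is at most
$$\sum_{r\le k}\frac{96\,\varepsilon r}{t^2k}+\sum_{r>k}\frac{4\varepsilon k}r\le\frac{200\,\varepsilon}{t^2}.\qquad\square$$

*Sufficiency.* Suppose $r\,\mathbb P(\xi^*>r)\to0$. As $K$ increases to $\mathbb S$, we have $\mathbb P(\eta>0)\to0$. So for each $\varepsilon>0$, some finite $K$ satisfies the hypothesis of Lemma 6.1.

Put $\beta_n:=n/\mathbb E(\tau_1\wedge n)\ge1$. Markov's inequality gives $\mathbb P(L_n(o)\le k)=\mathbb P(\tau_k>n)\le k/\beta_n$. Wald's identity, applied to the excursion lengths truncated at $n$, gives $\mathbb EL_n(o)\le2\beta_n$. Thus, for $0<\delta<1$, with probability at least $1-3\delta$,
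$$\delta\beta_n<L_n(o)\le k:=\lfloor\beta_n/\delta\rfloor.$$
On this event every favorite site $x$ has $S_k(x)>\delta^2k$. Therefore
$$\mathbb P(\mathbb F(n)\not\subset K)\le3\delta+200\,\varepsilon/\delta^4\qquad\text{for all }n\ge1.$$
This proves tightness. The assertions about $\mathscr M$ follow from (6.1), from $\pi(o)=1$, and from $\pi\le8\varepsilon$ outside $K$.

*Necessity.* Suppose $r\,\mathbb P(\xi^*>r)\ge c$ along a sequence $r\to\infty$. If $\sup\pi=\infty$, then $\mathscr M$ is empty and (6.1) rules out tightness.

Otherwise put $k:=\lfloor r/(4\sup\pi)\rfloor$. Let $E$ be the event that one of the first $k$ excursions has maximal local time greater than $r$. Along the sequence, $\mathbb P(E)\ge c_1>0$ for large $r$.

Let $n$ be a median of $\tau_k$ conditionally on $E$. The events $E\cap\{\tau_k\le n\}$ and $\{\tau_{2k}-\tau_k\ge n\}$ are independent, and each has probability at least $c_1/2$. When both occur, $L_n^*>r$ and $L_n\le S_{2k}$.

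For every finite $K$, the law of large numbers gives $\mathbb P(\max_KS_{2k}\ge r)\to0$. Hence
$$\limsup_n\mathbb P(\mathbb F(n)\cap K=\emptyset)\ge c_1^2/4,$$
with $c_1$ independent of $K$. So the favorite sites are not tight. $\square$

### 6.3. Proof of (iii)

As at the start of Section 5, $L_n^*\to\infty$. This settles the transient case, so assume that the walk is recurrent. Then $\pi\equiv1$. As in [3], we compare local times at the returns to $o$.

Let $g(x,y)$ be the Green function of the walk killed at $o$, and put $g(x):=g(x,x)$. For $x\ne o$, the variable $\xi(x)$ is nonzero with probability $1/g(x)$, and is then geometric with mean $g(x)$. For $x,y\ne o$,
$$\mathbb E[\xi(x)\xi(y)]=2g(x,y)-1_{\{x=y\}},\qquad0\le g(x,y)\le g(x)\wedge g(y).$$

The quantity $g(x)$ is $d$ times the effective resistance between $o$ and $x$, so it changes by at most $d$ along an edge. It tends to infinity along any infinite simple path, because excursions are finite.

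Fix $0<\varepsilon<1/4$. For a large integer $u$, let $N:=\lfloor(\log\log u)^2\rfloor$. By the preceding remarks we can choose sites $x_1,\dots,x_N$ with
$$|g(x_i)-100^iu^{1-\varepsilon}|\le d.$$
Let $Y\in\mathbb R^N$ have coordinates $(\xi(x_i)-1)/\sqrt{2g(x_i)-2}$. They are centered with variance $1$, and their correlations are at most $(1+o(1))10^{-|i-j|}$ in absolute value. So the eigenvalues of the covariance matrix lie in $[1/2,2]$. Also $\mathbb E|Y|^3\le u^{(1-\varepsilon)/2+o(1)}$.

Let $W_k$ be the sum of these vectors over the first $k$ excursions. Let $f(y)$ be the Euclidean norm of the positive part of $y$; this function is convex and $1$-Lipschitz. For the Gaussian vector $Z$ with the covariance of $Y$,
$$\mathbb Ef(Z)\ge N^{-1/2}\sum_i\mathbb EZ_i^+=\sqrt{N/(2\pi)}.$$
Gaussian concentration and Fact 2.4 give
$$\mathbb P\big(f(W_u)\le\tfrac13\sqrt{Nu}\big)\le e^{-cN}+u^{-\varepsilon/3}\le2e^{-cN}.$$

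Suppose that $f(W_k)\le\frac16\sqrt{Nu}$ for some $k\in[0.99u,u]$, and stop at the first such $k$. By Chebyshev's inequality, $|W_u-W_k|\le\frac16\sqrt{Nu}$ with conditional probability at least $1/2$. So such a $k$ exists with probability at most $4e^{-cN}$.

This bound is summable along $u=\lfloor1.01^j\rfloor$, and the intervals $[0.99u,u]$ cover all large integers. When $f(W_k)>\frac16\sqrt{Nu}$, some coordinate of $W_k$ exceeds $\sqrt u/6$. Therefore, almost surely for large $k$,
$$\max_xS_k(x)\ge k+k^{1-\varepsilon/2}.\tag{6.2}$$

Now let $r:=k^{1/2-2\varepsilon}$. The ball $\mathbb B(o,r)$ has at most $d^{r+1}$ sites, and $g\le dr$ on it. Since $\mathbb E\xi(x)^j\le j!\,g(x)^{j-1}$ for $x\ne o$, Bernstein's inequality gives
$$\mathbb P\Big(\max_{\mathbb B(o,r)}S_{k+1}\ge k+k^{1-\varepsilon}\Big)\le d^{r+1}e^{-c\sqrt k}.$$
This is summable in $k$. By (6.2), for large $k$ the ball contains no favorite site during $[\tau_k,\tau_{k+1})$. As $\varepsilon$ is arbitrary, (iii) follows. $\square$

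## 7. Proofs of Corollaries 1.3 and 1.4

*Proof of Corollary 1.3.* The lower bound is Theorem 1.1(i). A recurrent vertex-transitive graph has at most quadratic growth [18, Section 5], so Theorem 1.1(ii) applies to it. In the second case (1.2) holds because $R_n\le n+1$, so Theorem 1.1(iii) applies. $\square$

For the walk on a Galton–Watson tree, put
$$\beta:=\kappa\wedge2,\qquad V(x):=-\sum_{\varnothing<y\le x}\log A(y),\qquad H_x:=\sum_{z\le x}e^{V(z)-V(x)},$$
where $\le$ is the ancestral order. Let $\overline T_n$ be the time of the $n$-th step from $\overleftarrow\varnothing$ to $\varnothing$.

**Fact 7.1** ([5, Section 2.3]). *Almost surely on survival, $\overline T_n=n^{\beta+o(1)}$, and the largest generation visited by time $\overline T_n$ is $n^{\beta-1+o(1)}$.*

*Given the environment and $x\ne\varnothing$, the variable $L_{\overline T_n}(x)$ is a sum of $n$ independent terms. Each is nonzero with probability $e^{-V(x)}/H_x$, and is then geometric with mean $\Lambda_xH_x$.*

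*Proof of Corollary 1.4.* On survival, $L_n(\overleftarrow\varnothing)/L_n(\varnothing)\to1/\Lambda_\varnothing<1$. So the artificial parent is eventually not a favorite site. Time $0$ is not counted in [5]; this does not affect the proof, since Theorem 1.5 is uniform in the starting point.

We show that, for large $m$, every favorite site with local time $m$ is joined to its parent by an $m^{-1/10}$-edge.

*Step 1: the transition to the parent.* Let $1<s<\beta$, so that $\psi(s)<1$. For independent nonnegative variables,
$$\mathbb E\Big(\sum_iY_i\Big)^s\le\Big(\sum_i\mathbb EY_i\Big)^s+\sum_i\mathbb EY_i^s.$$
By Fact 7.1, the quenched $s$-th moment of $L_{\overline T_n}(x)$ is therefore at most
$$2\Lambda_x^s\big(n^se^{-sV(x)}+ne^{-V(x)}H_x^{s-1}\big).$$
Since $H_x^{s-1}\le\sum_{z\le x}e^{(s-1)(V(z)-V(x))}$, the branching property gives, for each generation $g$,
$$\mathbf E\sum_{|x|=g}e^{-sV(x)}=\psi(s)^g,\qquad\mathbf E\sum_{|x|=g}e^{-V(x)}H_x^{s-1}\le\sum_{j\ge0}\psi(s)^j<\infty.$$

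The variable $\Lambda_x$ is independent of the environment up to generation $|x|$, and has a moment of order $\alpha$. With $\delta:=\alpha-\beta>0$ and any $\varepsilon>0$, we obtain the annealed bound
$$\mathbb E\sum_{1\le|x|\le n^{\beta-1+\varepsilon}}\Lambda_x^\delta\,L_{\overline T_n}(x)^s\le c\,n^{\beta+\varepsilon}.$$
The probability that one of these sites has both $L_{\overline T_n}(x)\ge n/2$ and $\Lambda_x>n^{1/30}$ is thus at most $c\,n^{\beta+\varepsilon-s-\delta/30}$. For $s$ close to $\beta$ and $\varepsilon$ small, this is summable along $n=2^i$.

Between times $\overline T_{n/2}$ and $\overline T_n$, the maximal local time is at least $n/2$. By Fact 7.1 and the Borel–Cantelli lemma, almost surely for large $m$, whenever $x$ is a favorite site with local time $m$,
$$p(x,\overleftarrow x)\ge(2m)^{-1/30}\qquad\text{and the range is at most }m^3.\tag{7.1}$$

*Step 2: the transition from the parent.* Fix the environment. The successive departures from a site $x$ are independent with law $p(x,\cdot)$, and they are independent of the path up to the first visit to $x$. Except with probability $cme^{-c'\sqrt m}$:

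* each neighbor $y$ receives at most $2mp(x,y)+\sqrt m$ of the first $m$ departures;
* the parent receives at least $\frac12mp(x,\overleftarrow x)-\sqrt m$ of the first $m-1$.

These are binomial tail bounds. To sum the first over $y$, use $\mathbb P(\mathrm{Bin}(m,p)\ge j)\le mp\,\mathbb P(\mathrm{Bin}(m-1,p)\ge j-1)$. Almost surely for large $m$, both properties hold for the first $m^3$ visited sites.

Let $x$ be a favorite site with local time $m$. Its parent has been visited at most $m$ times, and the edge between them has been crossed equally often in both directions, up to one. Hence
$$\tfrac12mp(x,\overleftarrow x)-\sqrt m\le2mp(\overleftarrow x,x)+\sqrt m+1.$$
By (7.1), for large $m$,
$$p(x,\overleftarrow x)\,p(\overleftarrow x,x)\ge cm^{-1/15}\ge m^{-1/10}.$$

*Step 3: conclusion.* Following parents leads out of any finite subset of the tree. So for large $m$, every set of favorite sites with local time $m$ is $m^{-1/10}$-open.

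Apply Theorem 1.5 in the fixed environment, with $k=3$, $v=\rho=1$, $R=m^3$ and $q=m^{-1/10}$. The bound is $c(\log m)^{3/2}m^{-6/5}$, which is summable. The Borel–Cantelli lemma completes the proof. $\square$
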